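\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Pk}{\Phi_{[k]}}
\newcommand{\De}{\Delta_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The maximal order of the affine quermassintegrals and their
local maximality at the simplex
\footnotetext{2020 Mathematics Subject Classification 52A40, 52A23.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximum of the normalized affine quermassintegral $\Pk$ over all
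$n$-dimensional convex bodies is shown to be of order
$\sqrt{n/k}\,\min\{k,\log(en/k)\}^{1/2}$ for every $1\le k<n$, and the
simplex has this order. This gives a negative answer to the question
of Dafnis and Paouris whether the order is $\sqrt{n/k}$, and proves
Lutwak's conjectured reverse inequality up to an absolute constant.
Near the simplex the exact inequality is obtained, with the optimal
stability exponent $k$, by adapting the method that Kim and Reisner
used for the volume product.
\end{abstract}

\section{Introduction and Preliminaries}

By a \emph{convex body} we mean a convex compact subset of $\R^n$ that
has interior points. We write $|K|$ for volume in the appropriate
dimension, $h_K$ for the support function and $\omega_k$ for the volume
of the Euclidean unit ball of $\R^k$. When the origin is interior to
$K$, the polar body is $K^\circ=\{y:h_K(y)\le1\}$ and the gauge is
$\|\cdot\|_K=h_{K^\circ}$. Let $\nu$ be the Haar probability measure on
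the Grassmannian $G_{n,k}$, and let $P_H$ be the orthogonal projection
onto $H\in G_{n,k}$.

For $1\le k\le n-1$, the \emph{normalized affine quermassintegral} of a
convex body $K$ is
$$
\Pk(K)=|K|^{-1/n}\Big(\int_{G_{n,k}}|P_HK|^{-n}\,d\nu(H)\Big)^{-1/(kn)} .
$$
These integrals were introduced by Lutwak \cite{Lu1}, and Grinberg
\cite{Gr} showed that $\Pk$ is invariant under invertible affine maps.
Lutwak \cite{Lu2} conjectured that ellipsoids are the minimizers. This
was proved up to an absolute constant by Paouris and Pivovarov
\cite{PP}, and exactly by E.~Milman and Yehudayoff \cite{MY}. The
reverse part of Lutwak's conjecture (see the formulation in \cite{Tz})
is that
\begin{equation}\label{eq:lutwak}
\Pk(K)\le\Pk(S),
\end{equation}
$S$ being a simplex in $\R^n$. For $k=n-1$ this is Zhang's projection
inequality \cite{Zh}. For $k=1$ it is Makai's inequality
\begin{equation}\label{eq:makai}
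|K|\,|(K-K)^\circ|\ge\frac{n+1}{n!},
\end{equation}
which Lian and Xue \cite{LX} recently deduced from the symmetric
Mahler inequality of the preprint \cite{OA}. We know of no case with
$2\le k\le n-2$ in which (\ref{eq:lutwak}) has been proved.

The value of $\Pk$ at a ball is of order $\sqrt{n/k}$. Dafnis and
Paouris \cite{DP} asked whether all convex bodies have this order, that
is, whether
\begin{equation}\label{eq:DP}
\Pk(K)\le C\sqrt{n/k}
\end{equation}
with an absolute constant $C$. The case $k=1$ is the theorem of
Bourgain and V.~Milman \cite{BM}. In \cite{DP} the bound (\ref{eq:DP})
was obtained with the additional factor
$\min\{\log n,\frac nk\sqrt{\log(en/k)}\}$. Chasapis and Skarmogiannis
\cite{CS} verified it for classes of random polytopes, and its relation
to the Shephard problem is discussed in \cite{GK}. The factor $\log n$
comes from a mean width estimate; the optimal estimates for mean width
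and metric entropy are due to Paouris and Pathak \cite{PPa}.

Our main result settles the problem of Dafnis and Paouris by
determining the correct order for all $k$ and $n$. Put
$$
\rho(n,k)=\min\{k,\log(en/k)\}.
$$

\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ with the following property. If
$1\le k\le n-1$, $K$ is a convex body in $\R^n$ and $S$ is a simplex in
$\R^n$, then
$$
\Pk(K)\le C\sqrt{\frac nk\,\rho(n,k)}
\qquad\text{and}\qquad
\Pk(S)\ge c\sqrt{\frac nk\,\rho(n,k)} .
$$
\end{theorem}

Thus (\ref{eq:DP}) fails whenever $k$ and $n/k$ both tend to infinity,
while (\ref{eq:lutwak}) is true up to an absolute constant. Central
symmetry does not save (\ref{eq:DP}): the cross-polytope $B_1^n$
contains a simplex of volume $2^{-n}|B_1^n|$, so
$\Pk(B_1^n)\ge\frac12\Pk(S)$.

For the exact inequality we need the \emph{Banach--Mazur distance}
$d_{BM}(K,L)$. It is the infimum of those $d$ for which
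$L'\subset K'\subset dL'$ holds with some invertible affine images
$K',L'$ of $K,L$. Extending work of Nazarov, Petrov, Ryabogin and
Zvavitch \cite{NPRZ} on the cube, Kim and Reisner proved the following
about the volume product $\mathcal P(K)=\min_z|K||(K-z)^\circ|$.

\medskip
\noindent\textbf{Theorem} \cite{KR} {\it If $d_{BM}(K,S)=1+\delta$ and
$\delta$ is sufficiently small in terms of $n$, then
$\mathcal P(K)\ge\mathcal P(S)+c(n)\delta$, where $c(n)>0$.}
\medskip

Their idea is to place $K$ inside a simplex so that it contains the
centroids of the facets, to use points of $K^\circ$ close to the dual
faces, and to compare the first order changes of volume cone by cone.
We carry this over to projections of every dimension.

\begin{theorem}\label{th:local}
For every $n\ge2$ there are $\delta(n),c(n)>0$ such that, if
$1\le k\le n-1$ and $d_{BM}(K,S)=1+\delta$ with $0<\delta<\delta(n)$,
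then
$$
\Pk(K)\le\Pk(S)-c(n)\,\delta^k .
$$
The exponent $k$ cannot be replaced by a smaller one.
\end{theorem}

For small $k$ the proof of Theorem~\ref{th:main} also yields the
asymptotically exact constant, which does not depend on $k$. The next
statement is the only one that uses (\ref{eq:makai}), and so the only
one that relies on the preprints \cite{LX,OA}.

\begin{theorem}\label{th:asymp}
If $n\to\infty$ and $1\le k=o(\log n)$, then both $\max_K\Pk(K)$ and
$\Pk(S)$ are equal to $(1+o(1))\sqrt{2\pi n/e}$.
\end{theorem}

We do not prove the exact inequality (\ref{eq:lutwak}) for bodies far
from the simplex.

In \cite{NPRZ,KR} the gain in volume comes from a pyramid that an
exterior point spans with a facet of a polytope. Section~2 sums these
pyramids over all facets and averages over the point, keeping track of
the dimension. This is the source of the lower bound in
Theorem~\ref{th:main}. Section~3 contains a Gaussian estimate that is
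needed for the upper bound when $k$ is large.

Section~4 adapts the method of \cite{KR}. The main difference is that
for $k\ge2$ there need be no gain of order $\delta$, so errors of order
$\delta^2$ cannot be discarded. All errors have to be measured against
the gain itself. The three theorems are proved in Section~5.

We use the inequalities of Brunn--Minkowski and Minkowski freely, as
well as the Rogers--Shephard bound $|K-K|\le4^n|K|$ (see \cite{Sc}). For
an origin-symmetric convex body $L\subset\R^m$, the Bourgain--Milman and
Blaschke--Santal\'o inequalities read
\begin{equation}\label{eq:santalo}
c^m/m!\le|L||L^\circ|\le\omega_m^2\le(2\pi)^m/m!.
\end{equation}
Since $\int_L|L\cap(2z-L)|\,dz=2^{-m}|L|^2$, every convex body
$L\subset\R^m$ has a point $z$ with
\begin{equation}\label{eq:symm}
|(L-z)\cap(z-L)|\ge2^{-m}|L| .
\end{equation}
The letters $c,C$ stand for positive absolute constants whose values
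may change between occurrences. Any dependence on $n$ is indicated.

\section{Adding a vertex to a polytope}

Let $Q\subset\R^k$ be a polytope with the origin in its interior. Let
its $i$-th facet lie in the hyperplane $\ip{a_i}{x}=1$, and let
$\lambda_i|Q|$ be the volume of the cone over this facet with apex $0$.
Then $\sum\lambda_i=1$ and $\sum\lambda_ia_i=0$. The polytope
$\conv(Q,x)$ is obtained from $Q$ by adding the pyramids with apex $x$
over the facets visible from $x$. Hence
\begin{equation}\label{eq:pyramids}
|\conv(Q,x)|=|Q|\Big(1+\sum_i\lambda_i\big(\ip{a_i}{x}-1\big)_+\Big).
\end{equation}
In particular, for $t>0$ the set
$Q_t=\{x:|\conv(Q,x)|\le(1+t)|Q|\}$ is a convex body. It is an
illumination body in the sense of Werner \cite{W}.

We need two facts about centroid bodies. Let $X$ be uniformly
distributed in an origin-symmetric convex body $M\subset\R^k$, let
$1\le p\le k$, and define $Z_p$ by $h_{Z_p}(a)=(\E|\ip aX|^p)^{1/p}$.
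By the inequality of Lutwak, Yang and Zhang \cite{LYZ}, the ratio
$|Z_p|/|M|$ is smallest when $M$ is a ball, which gives
\begin{equation}\label{eq:LYZ}
|Z_p|^{1/k}\ge c\sqrt{p/k}\,|M|^{1/k}.
\end{equation}
Borell's lemma gives $h_{Z_{2p}}\le Ch_{Z_p}$ (see \cite{BGVV}). So, by
the Paley--Zygmund inequality, there is an absolute constant
$\beta\ge1$ with
\begin{equation}\label{eq:PZ}
\mathbb P\big(|\ip aX|\ge\tfrac12h_{Z_p}(a)\big)\ge e^{-\beta p}
\qquad(a\in\R^k).
\end{equation}
These two facts were combined in \cite{DGT} to estimate the volume of
random polytopes.

\begin{proposition}\label{prop:illum}
For all $t>0$ and $1\le p\le k$,
$$
|Q_t|^{1/k}\le C\sqrt{k/p}\,\big(1+e^{\beta p}t\big)\,|Q|^{1/k}.
$$
\end{proposition}

\begin{proof}
By (\ref{eq:symm}), choose $z$ such that $M=(Q_t-z)\cap(z-Q_t)$ has
volume at least $2^{-k}|Q_t|$. Put $s_i=1-\ip{a_i}{z}$, so that
$\sum\lambda_is_i=1$. If $x\in M$ then $z\pm x\in Q_t$, and
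(\ref{eq:pyramids}) gives
$$
\sum_i\lambda_i\big(|\ip{a_i}{x}|-s_i\big)_+\le2t .
$$
Averaging over $x\in M$ and using (\ref{eq:PZ}), we obtain
$$
2t\ge e^{-\beta p}\sum_i\lambda_i\big(\tfrac12h_{Z_p}(a_i)-s_i\big)_+
\ge e^{-\beta p}\Big(\frac12\sum_i\lambda_ih_{Z_p}(a_i)-1\Big).
$$
The last sum is the mixed volume $V(Q,\dots,Q,Z_p)$ divided by $|Q|$.
By Minkowski's first inequality it is at least $(|Z_p|/|Q|)^{1/k}$.
Thus $|Z_p|^{1/k}\le(2+4e^{\beta p}t)|Q|^{1/k}$, and (\ref{eq:LYZ})
finishes the proof.
\end{proof}

For an integer $j>k$ define
\begin{equation}\label{eq:bj}
b_j=\sup_Q\ |Q|^{j-1}\int_{\R^k}|\conv(Q,x)|^{-j}\,dx,
\end{equation}
the supremum being taken over all $k$-dimensional polytopes in $\R^k$.
The expression is unchanged when $Q$ is translated.

\begin{proposition}\label{prop:bj}
For all $j>k$ and $0<\tau\le1$,
\begin{enumerate}
\item $b_j^{1/k}\le C\sqrt{k/\rho(j,k)}$;
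\item $b_j\le(1+\tau)^k+\big(1+(\tau/6)^k\big)^{-(j-k-1)}\,b_{k+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Take $p=\max\{1,\rho(j,k)/\beta\}$. Then $1\le p\le k$ and
$e^{\beta p}\le e^\beta j/k$. By Proposition~\ref{prop:illum},
\begin{align*}
|Q|^{j-1}\int|\conv(Q,x)|^{-j}\,dx
&=\int_0^\infty\frac{j}{(1+t)^{j+1}}\,\frac{|Q_t|}{|Q|}\,dt\\
&\le\Big(\frac{Ck}{p}\Big)^{k/2}
\int_0^\infty\frac{j\,\big(1+(jt/k)^k\big)}{(1+t)^{j+1}}\,dt .
\end{align*}
The last integral equals $1+(j/k)^k\binom{j-1}{k}^{-1}$. This is at
most $1+2^k$, because $\binom{j-1}{k}\ge(\frac{j-1}{k})^k$.

2. By (\ref{eq:symm}) we may assume that $M=Q\cap(-Q)$ has volume at
least $2^{-k}|Q|$. The points $x\in(1+\tau)Q$ contribute at most
$(1+\tau)^k$ to (\ref{eq:bj}). For any other $x$ there is an $i$ with
$\ip{a_i}{x}>1+\tau$. On the subset $(1-\frac\tau3)x+\frac\tau3M$ of
$\conv(Q,x)$ we then have
$$
\ip{a_i}{\cdot}>\Big(1-\frac\tau3\Big)(1+\tau)-\frac\tau3\ge1 .
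$$
This subset is therefore disjoint from $Q$, and
$|\conv(Q,x)|\ge(1+(\tau/6)^k)|Q|$. Apply this to $j-k-1$ of the $j$
factors in the integrand. What remains is at most $b_{k+1}$.
\end{proof}

\section{Gaussian measure of dilates}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and let $G,G'$
be independent random vectors with law $\gamma$. Following Bobkov
\cite{Bo}, we say that an origin-symmetric convex body $A$ is in
\emph{maximal Gaussian position} if $\gamma(A)\ge\gamma(BA)$ for all
$B\in SL_n$. Every such body has an $SL_n$-image in this position,
since the minimal width of $BA$ tends to $0$ as $\|B\|\to\infty$.

This position is also the starting point of \cite{PPa} and \cite{CoS},
where closely related estimates are proved, and we claim no novelty for
Proposition~\ref{prop:gauss}. We give a short proof of the form that we
need. The idea of comparing with a Gaussian vector for as long as a
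covariance matrix stays bounded below goes back to Eldan and Lehec
\cite{EL}.

\begin{lemma}\label{lem:laplace}
Let $A$ be in maximal Gaussian position, with $|A|=1$. If $\Psi$ is a
smooth function on $\R^n$ with $0\le D^2\Psi\le I$, then for all
$s\ge C$,
$$
\E\tr D^2\Psi(G)\le\frac s4\,\E\,h_A(\nabla\Psi(G))+ne^{-cs^2}.
$$
\end{lemma}

\begin{proof}
Let $\mu$ be $\gamma$ conditioned on $A$. Differentiating
$\gamma(e^{tB}A)$ at $t=0$ for traceless $B$ shows that the covariance
matrix of $\mu$ is a multiple of $I$. By V.~Milman's theorem on
$M$-ellipsoids \cite{Mi}, some $SL_n$-image of $A$ meets the centered
ball of volume $1$ in a set of volume at least $e^{-Cn}$. Hence
$\gamma(A)\ge e^{-Cn}$, and the density of $\mu$ is at most $e^{Cn}$.
It follows that $\mu(|x|\le c\sqrt n)\le\frac12$. So the covariance
matrix is at least $\alpha I$ for an absolute constant
$\alpha\in(0,1]$.

By Caffarelli's contraction theorem \cite{Ca}, $\mu$ is the image of
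$\gamma$ under a $1$-Lipschitz map $T:\R^n\to A$ which is the gradient
of a convex function. Thus $0\le DT\le I$ almost everywhere, and
$\E T(G)=0$. For $0\le r\le\frac12$ put
$$
M_r(x)=\E\,DT\big(rx+\sqrt{1-r^2}\,G'\big).
$$
Then $M_r(x)\ge0$, and $\E M_r(G)$ is the constant matrix $M_0$. For a
unit vector $e$, the Gaussian Poincar\'e inequality gives
$\alpha\le\E|DT(G)e|^2\le\ip{M_0e}{e}$. So $M_0\ge\alpha I$.

Let $N_r$ be the number of eigenvalues of $M_r(G)$ that are smaller
than $\alpha/2$. We estimate its mean. Integration by parts gives
$$
\partial_iM_r(x)=\frac r{\sqrt{1-r^2}}\,
\E\,G_i'\,DT\big(rx+\sqrt{1-r^2}\,G'\big),
$$
and Bessel's inequality gives $\sum_i|\partial_iM_r(x)e|^2\le2r^2$.
That is, $\sum_i(\partial_iM_r)^2\le2r^2I$. For an integer $q\ge1$, the
Maurey--Pisier inequality \cite{Pi} says that
$$
\E\tr\big(M_r(G)-M_0\big)^{2q}\le
\E\tr\Big(\frac\pi2\sum_iG_i'\,\partial_iM_r(G)\Big)^{2q}.
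$$
The noncommutative Khintchine inequality \cite{Bu} says that
$\E\tr(\sum G_i'B_i)^{2q}\le(2q)^q\tr(\sum B_i^2)^q$ for fixed
symmetric matrices $B_i$. So the right hand side is at most
$n(\pi^2qr^2)^q$. Since $M_0\ge\alpha I$, the matrix $M_r(G)-M_0$ has at
least $N_r$ eigenvalues below $-\alpha/2$. Therefore
$$
\E N_r\le n\big(4\pi^2qr^2/\alpha^2\big)^q .
$$
Put $r_0=8/(\alpha s)$ and $q=\lfloor\alpha^2/(4e\pi^2r_0^2)\rfloor$.
If $s\ge C$, then $r_0\le\frac12$, $q\ge1$, and
$\E N_r\le ne^{-q}\le ne^{-cs^2}$ for all $r\le r_0$.

Finally, consider
$g(r)=\E\ip{\nabla\Psi(G)}{T(rG+\sqrt{1-r^2}\,G')}$. We have $g(0)=0$,
and $g(r_0)\le\E h_A(\nabla\Psi(G))$ because $T$ takes values in $A$.
Expanding the two Lipschitz maps in Hermite polynomials gives
$$
g'(r)=\E\tr\big(D^2\Psi(G)M_r(G)\big).
$$
Now $M_r(G)\ge\frac\alpha2(I-\Pi)$ for an orthogonal projection $\Pi$
of rank $N_r$, and $0\le D^2\Psi\le I$. Hence
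$g'(r)\ge\frac\alpha2\big(\E\tr D^2\Psi(G)-\E N_r\big)$. Integrate over
$[0,r_0]$ and note that $\alpha r_0/2=4/s$.
\end{proof}

\begin{proposition}\label{prop:gauss}
If $A$ is in maximal Gaussian position and $|A|=1$, then
$\gamma(sA)\ge\exp(-ne^{-cs^2})$ for all $s\ge C$.
\end{proposition}

\begin{proof}
The function
$$
p(s,x)=\gamma(sA-x)=(2\pi)^{-n/2}s^n\int_Ae^{-|sy-x|^2/2}\,dy
$$
is smooth and positive. Differentiating under the integral shows that
$s\,\partial_sp+\ip x{\nabla p}+\tr D^2p=0$, where $\nabla$ and $D^2$
act on $x$. For $\Psi_s=-\log p(s,\cdot)$ this becomes
\begin{equation}\label{eq:pde}
-s\,\partial_s\Psi_s=\ip x{\nabla\Psi_s}+\tr D^2\Psi_s-|\nabla\Psi_s|^2 .
\end{equation}
The function $\Psi_s$ is even, and it is convex by Pr\'ekopa's theorem.
Also $I-D^2\Psi_s(x)$ is the covariance matrix of $x+G$ conditioned on
$sA$. So $0\le D^2\Psi_s\le I$. For $a\in A$ and $t>0$ we have
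$sA+ta\subset(s+t)A$, hence $\Psi_{s+t}(x)\le\Psi_s(x-ta)$. Letting
$t\to0$ gives $h_A(\nabla\Psi_s)\le-\partial_s\Psi_s$.

Put $u(s)=-\E\,\partial_s\Psi_s(G)\ge0$. By (\ref{eq:pde}), Gaussian
integration by parts and Lemma~\ref{lem:laplace},
$$
s\,u(s)\le2\,\E\tr D^2\Psi_s(G)\le\frac s2\,u(s)+2ne^{-cs^2}.
$$
The first inequality shows that $u(s)$ is finite, so
$u(s)\le4ne^{-cs^2}/s$. As $s\to\infty$, $\Psi_s$ decreases to $0$
pointwise. Since $\Psi_s$ is minimal at the origin, we conclude that
$$
-\log\gamma(sA)=\Psi_s(0)\le\E\Psi_s(G)=\int_s^\infty u(t)\,dt
\le ne^{-cs^2}
$$
when $s$ exceeds a suitable absolute constant.
\end{proof}

\section{Construction of auxiliary functions}

In this section $\De$ is a regular simplex centered at the origin, with
unit vertices $v_0,\dots,v_n$. The vertices of $\De^\circ$ are
$a_i=-nv_i$. The facet $F_i=\{y\in\De:\ip{a_i}y=1\}$ is opposite to
$v_i$ and has centroid $c_i=-v_i/n$. As in \cite{KR}, we consider a
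convex body $K$ with
\begin{equation}\label{eq:normal}
K\subset\De\subset(1+\eps)K,\qquad c_0,\dots,c_n\in K,
\end{equation}
where $\eps\in(0,1]$ is the least number for which the second inclusion
holds. Then $\De^\circ\subset K^\circ\subset(1+\eps)\De^\circ$.

Fix $\theta\in(0,1]$, and define for $y\in F_i$
\begin{align*}
\varphi_i(y)&=\max\{\ip ay-1:\ a\in K^\circ\}=\|y\|_K-1,\\
\psi_i(y)&=\max\{\ip ay-1:\ a\in K^\circ,\ |a-a_i|\le\theta\}.
\end{align*}
These functions are convex and continuous, satisfy
$0\le\psi_i\le\varphi_i\le\eps$, and vanish at $c_i$. They take the
place of the auxiliary polytopes of \cite{KR}: the $\varphi_i$
determine the volume of $K$, and the $\psi_i$ will control its
projections.

Write $\av_\sigma$ for the mean value over a face $\sigma$. If
$f=(f_i)$ is a family of functions on the facets and $0\le j\le n-1$,
let $\A_j(f)$ be the average of $\av_\sigma f_i$ over all pairs
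$(i,\sigma)$ in which $\sigma$ is a $j$-dimensional face of $F_i$.

\begin{lemma}\label{lem:faces}
If every $f_i$ is convex and continuous and $f_i(c_i)=0$, then
$$
\frac n{n-1}\,\A_{n-1}(f)\le\A_{n-2}(f)\le\dots\le\A_0(f).
$$
\end{lemma}

\begin{proof}
Let $\sigma\subset F_i$ be a face of dimension $j\ge1$, with centroid
$c_\sigma$. A uniform point of $\sigma$ can be written as
$c_\sigma+R(Y-c_\sigma)$, where $Y$ is uniform on the relative boundary
of $\sigma$, and $R$ is independent of $Y$ with density $jr^{j-1}$ on
$[0,1]$. By convexity,
$$
\av_\sigma f_i\le\frac1{j+1}f_i(c_\sigma)+\frac j{j+1}\,\E f_i(Y).
$$
We always have $f_i(c_\sigma)\le\E f_i(Y)$, and $f_i(c_\sigma)=0$ when
$j=n-1$. It remains to average over $(i,\sigma)$.
\end{proof}

\begin{lemma}\label{lem:trunc}
If $1\le k\le n-1$ and $\eps<\theta/(3n)$, then
\begin{enumerate}
\item $\A_{n-1}(\varphi)\le
\big(1-\frac1n+9n^3\eps\theta^{-2}\big)\A_{k-1}(\psi)$;
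\item $\A_{k-1}(\psi)\ge c(n)\,\theta\,\eps^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in F_i$, and let $a\in K^\circ$ attain the maximum that defines
$\varphi_i(y)$. Since $|a-a_i|\le3n$, the point
$a_i+\frac\theta{3n}(a-a_i)$ is admissible for $\psi_i(y)$. Hence
\begin{equation}\label{eq:crude}
\psi_i\ge\frac\theta{3n}\,\varphi_i .
\end{equation}

1. Put $\eta=3n\eps/\theta$, and suppose that $y=c_i+r(y'-c_i)$ with
$y'\in F_i$ and $0\le r\le1-\eta$. For $l\ne i$ we have
$\ip{a_l}{c_i}<0$, so $\ip{a_l}y\le1-\eta$. Write
$a=(1+\eps)\sum t_la_l$ with $t_l\ge0$ and $\sum t_l=1$. Then
$$
1\le\ip ay\le(1+\eps)\big(1-\eta(1-t_i)\big),
$$
so $1-t_i\le\eps/\eta$. It follows that
$|a-a_i|\le n\eps+2n\eps/\eta\le\theta$, and hence
$\varphi_i(y)=\psi_i(y)$.

Now write a uniform point of $F_i$ as $c_i+R(Y-c_i)$, as in the
previous proof. The event $R>1-\eta$ has probability at most $n\eta$,
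and $\varphi_i(c_i+R(Y-c_i))\le\varphi_i(Y)$ by convexity. Using
Lemma~\ref{lem:faces} and (\ref{eq:crude}), we get
$$
\A_{n-1}(\varphi)\le\A_{n-1}(\psi)+n\eta\,\A_{n-2}(\varphi)
\le\Big(1-\frac1n+\frac{3n^2\eta}\theta\Big)\A_{n-2}(\psi).
$$
Finally $\A_{n-2}(\psi)\le\A_{k-1}(\psi)$, because $k-1\le n-2$.

2. By minimality of $\eps$, some vertex $v$ of $\De$ has
$\|v\|_K=1+\eps$. Choose a $(k-1)$-dimensional face $\sigma$ containing
$v$, and a facet $F_i\supset\sigma$. The gauge of $K$ is
$2n$-Lipschitz, so $\varphi_i\ge\eps/2$ on
$v+\frac\eps{8n}(\sigma-v)$. Thus
$\av_\sigma\varphi_i\ge\frac\eps2(\frac\eps{8n})^{k-1}$, and the claim
follows from (\ref{eq:crude}).
\end{proof}

\begin{lemma}\label{lem:proj}
For every $\kappa\in(0,1)$ there are $\theta\in(0,1]$ and $\eps_0>0$,
depending only on $n$, $k$ and $\kappa$, such that $\eps\le\eps_0$
implies
$$
\int|P_HK|^{-n}\,d\nu\ge
\exp\big(kn(1-\kappa)^3\A_{k-1}(\psi)\big)\int|P_H\De|^{-n}\,d\nu .
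$$
\end{lemma}

\begin{proof}
Call $H$ \emph{generic} if any $k+1$ of the points $P_Hv_i$ are
affinely independent. Almost every $H$ is generic. For such $H$ the
facets of $P_H\De$ are the simplices $P_H\sigma$, where $\sigma$ runs
over a certain family $\mathcal F(H)$ of $(k-1)$-dimensional faces of
$\De$. Let $\lambda_\sigma|P_H\De|$ be the volume of
$\conv(0,P_H\sigma)$, so that $\sum\lambda_\sigma=1$. Integrating in
polar coordinates over these cones gives
\begin{equation}\label{eq:cones}
\frac{|P_HK|}{|P_H\De|}=\sum_{\sigma\in\mathcal F(H)}\lambda_\sigma\,
\av_{y\in\sigma}\|P_Hy\|_{P_HK}^{-k}.
\end{equation}

Fix $\sigma\in\mathcal F(H)$, and let $I=\{i:\sigma\subset F_i\}$, a set
of $n-k+1$ indices. Let $w\in H$ be the vector with $\ip wy=1$ on
$\sigma$. Then $\ip w{v_i}<1$ for $i\in I$. The barycentric coordinates
of $w$ in $\De^\circ$ are $u_i=(1-\ip w{v_i})/(n+1)$. Therefore
$$
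w=\sum_{i\in I}u_ia_i,\qquad u_i>0,\qquad\sum_{i\in I}u_i=1 .
$$
We claim that the linear map
$$
\R^I\to H^\perp\times\R,\qquad
t\mapsto\Big(P_{H^\perp}\sum t_ia_i,\ \sum t_i\Big)
$$
is invertible. The two spaces have the same dimension. If $t$ is in the
kernel, then $\sum t_ia_i$ lies in $H$ and is orthogonal to
$P_H\sigma$, which spans $H$. So $\sum t_ia_i=0$, and $t=0$ because any
$n$ of the $a_i$ are linearly independent.

By continuity of the inverse, the following holds if $\theta$ is small
enough in terms of $H$:
\begin{quote}
$(*)$ For every $\sigma\in\mathcal F(H)$ and all points $a_i'$,
$i\in I$, with $|a_i'-a_i|\le\theta$, there are numbers
$u_i'\ge(1-\kappa)u_i$ with $\sum u_i'=1$ and $\sum u_i'a_i'\in H$.
\end{quote}
Let $\Omega_\theta$ be the set of generic $H$ that satisfy $(*)$. It is
semialgebraic, hence measurable, and it increases to the set of all
generic subspaces as $\theta\downarrow0$. Let $m$ be the probability
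measure proportional to $|P_H\De|^{-n}d\nu(H)$. We fix $\theta$ with
$m(\Omega_\theta)\ge1-\kappa$. This choice does not involve $K$.

Let $H\in\Omega_\theta$, $\sigma\in\mathcal F(H)$ and $y\in\sigma$.
Apply $(*)$ to points $a_i'\in K^\circ$ at which the maxima
$\psi_i(y)$ are attained. The point $\sum u_i'a_i'$ belongs to
$K^\circ\cap H$, which is the polar of $P_HK$ in $H$. Hence
$$
\|P_Hy\|_{P_HK}\ge\sum_{i\in I}u_i'\big(1+\psi_i(y)\big)
\ge1+(1-\kappa)\sum_{i\in I}u_i\psi_i(y).
$$
Choose $\eps_0$ so that $(1+t)^{-k}\le1-(1-\kappa)kt$ for
$0\le t\le\eps_0$. Then (\ref{eq:cones}) gives, for
$H\in\Omega_\theta$,
$$
\frac{|P_HK|}{|P_H\De|}\le1-k(1-\kappa)^2
\sum_{\sigma\in\mathcal F(H)}\ \sum_{i:\,\sigma\subset F_i}
\lambda_\sigma u_i\,\av_\sigma\psi_i .
$$
For every other $H$ the ratio is at most $1$.

The weights $\lambda_\sigma u_i$ depend only on $H$ and on the pair
$(i,\sigma)$, and their sum is $1$. The symmetry group of $\De$
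preserves $m$ and $\Omega_\theta$, and it acts transitively on the
pairs $(i,\sigma)$ with $\sigma\subset F_i$ and $\dim\sigma=k-1$. So
after integration over $\Omega_\theta$ all pairs receive the same
weight, and
$$
\int\frac{|P_HK|}{|P_H\De|}\,dm\le1-k(1-\kappa)^3\A_{k-1}(\psi)
\le\exp\big(-k(1-\kappa)^3\A_{k-1}(\psi)\big).
$$
Jensen's inequality for the function $t^{-n}$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:local}
If $K$ satisfies (\ref{eq:normal}) and $\eps$ is small enough in terms
of $n$, then $\Pk(K)\le\Pk(\De)\exp(-c(n)\eps^k)$ for
$1\le k\le n-1$.
\end{proposition}

\begin{proof}
By polar coordinates and Jensen's inequality,
$$
\frac{|K|}{|\De|}=\A_{n-1}\big((1+\varphi)^{-n}\big)
\ge\exp\big(-n\A_{n-1}(\varphi)\big).
$$
Take $\theta$ and $\eps_0$ from Lemma~\ref{lem:proj} with
$\kappa=1/(12n)$, and let $\eps\le\min\{\eps_0,\theta^2/(36n^4)\}$. By
that lemma and the first part of Lemma~\ref{lem:trunc},
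\begin{align*}
\log\frac{\Pk(K)}{\Pk(\De)}
&\le\A_{n-1}(\varphi)-(1-3\kappa)\A_{k-1}(\psi)\\
&\le\Big(-\frac1n+\frac1{4n}+\frac1{4n}\Big)\A_{k-1}(\psi).
\end{align*}
Now use the second part of Lemma~\ref{lem:trunc}.
\end{proof}

\section{Proof of the Theorems}

We first express $\Pk$ in coordinates. For $j>k$ put
$$
z_j=\int_{\R^k}(1+|x|^2)^{-j/2}\,dx
=\pi^{k/2}\,\frac{\Gamma(\frac{j-k}2)}{\Gamma(\frac j2)},
\qquad Z=\prod_{j=k+1}^nz_j .
$$
Stirling's formula shows that
\begin{equation}\label{eq:zj}
\frac c{\sqrt j}\le z_j^{1/k}\le\frac C{\sqrt j},
\qquad\text{and}\qquad
z_j^{1/k}\sim\sqrt{2\pi/j}\quad\text{as } j/k\to\infty .
\end{equation}

\begin{lemma}\label{lem:chart}
For every convex body $K$ and every simplex $S$ in $\R^n$,
\begin{align}
\Pk(S)^{-n}&\le\frac{k!}{n!}\,Z^{-1/k}\prod_{j=k+1}^nb_j^{1/k},
\label{eq:S}\\
\Pk(K)^{-n}&\ge\frac{k!}{\pi^k}\,Z^{-1/k}\,|K|\,|(K-K)^\circ| .
\label{eq:K}
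\end{align}
\end{lemma}

\begin{proof}
For a $k\times(n-k)$ matrix $X$ let $W_X=[\,I_k\ X\,]$, and let $H_X$
be its row space. Almost every $k\times n$ matrix can be written
uniquely as $BW_X$ with $B\in GL_k$. In these coordinates Lebesgue
measure is $|\det B|^{n-k}\,dB\,dX$.

The row space of a Gaussian matrix has law $\nu$. Integrating out $B$,
with the substitution $B\mapsto B(W_XW_X^T)^{-1/2}$, we see that in the
coordinate $X$ the measure $\nu$ has density proportional to
$\det(W_XW_X^T)^{-n/2}$. For a positive definite $k\times k$ matrix $M$,
$$
\int_{\R^k}\det(M+xx^T)^{-j/2}\,dx=z_j(\det M)^{-(j-1)/2}.
$$
Integrating the columns of $X$ one at a time shows that the normalizing
constant is $Z$. Since $|W_XK|=\det(W_XW_X^T)^{1/2}|P_{H_X}K|$, we
obtain
\begin{equation}\label{eq:J}
\Pk(K)^{-n}=|K|\Big(\frac{J(K)}Z\Big)^{1/k},
\qquad J(K)=\int|W_XK|^{-n}\,dX .
\end{equation}

By affine invariance we may take $S=\conv(0,e_1,\dots,e_n)$, so that
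$|S|=1/n!$. If $x_{k+1},\dots,x_n$ are the columns of $X$, then
$W_XS=Q^{(n)}$, where
$$
Q^{(j)}=\conv(0,e_1,\dots,e_k,x_{k+1},\dots,x_j)\subset\R^k .
$$
By (\ref{eq:bj}), $\int|Q^{(j)}|^{-j}dx_j\le b_j|Q^{(j-1)}|^{-(j-1)}$.
Apply this for $j=n,\dots,k+1$, and note that $|Q^{(k)}|=1/k!$. We get
$J(S)\le(k!)^k\prod b_j$, which is (\ref{eq:S}).

For (\ref{eq:K}), consider the $k\times n$ matrices all of whose rows
lie in $(K-K)^\circ$. They form a set of measure $|(K-K)^\circ|^k$. Put
$L=W_XK$. The matrix $BW_X$ belongs to this set exactly when all rows
of $B$ lie in $(L-L)^\circ$. In that case $BL$ is contained in a cube
of side $1$, so $|\det B|\le1/|L|$. Moreover $|L-L|\ge2^k|L|$, and so
$|(L-L)^\circ|\le\pi^k/(k!\,|L|)$ by (\ref{eq:santalo}). Hence
$$
|(K-K)^\circ|^k\le\int|L|^{-(n-k)}\,|(L-L)^\circ|^k\,dX
\le\Big(\frac{\pi^k}{k!}\Big)^kJ(K).
$$
Together with (\ref{eq:J}) this gives (\ref{eq:K}).
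\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:main}]
We begin with the simplex. By (\ref{eq:S}), (\ref{eq:zj}) and the first
part of Proposition~\ref{prop:bj},
$$
\Pk(S)^{2n}\ge c^n\prod_{j=k+1}^n\frac jk\,\rho(j,k).
$$
Put $D=\frac nk\rho(n,k)$. The quotient $\rho(j,k)/j$ is non-increasing
for $j\ge k$, so $\frac jk\rho(j,k)\ge(j/n)^2D$ for $k\le j\le n$. The
case $j=k$ shows that $1\ge(j/n)^2D$ for all $j\le k$. Therefore
$$
\Pk(S)^{2n}\ge c^n\prod_{j=1}^n\Big(\frac jn\Big)^2D\ge(ce^{-2}D)^n,
$$
which is the required lower bound.

Now let $K$ be any convex body. By (\ref{eq:santalo}) and the
Rogers--Shephard bound, $|K||(K-K)^\circ|\ge c^n/n!$. By (\ref{eq:zj}),
$Z^{-1/k}\ge c^n(n!/k!)^{1/2}$. So (\ref{eq:K}) gives
$\Pk(K)^{-n}\ge c^n(n!)^{-1/2}$, and hence
\begin{equation}\label{eq:first}
\Pk(K)\le C\sqrt n .
\end{equation}

It remains to obtain the logarithmic bound. Since
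$|P_H(K-K)|\ge2^k|P_HK|$ and $|K-K|\le4^n|K|$, we have
$\Pk(K)\le2\Pk(K-K)$. We may thus assume that $K=-K$. After a linear
map we may also assume that $A=K^\circ$ has volume $1$ and is in
maximal Gaussian position. Then $|K|^{1/n}\ge c/n$ by
(\ref{eq:santalo}).

By Proposition~\ref{prop:gauss}, $\gamma(sA)\ge e^{-k}$ for
$s=C\sqrt{\log(en/k)}$. Hence $\E\|G\|_A^{-k}\ge(es)^{-k}$. Also
$\E|G|^{-k}=(2\pi)^{-k/2}z_n\le(C/\sqrt n)^k$. Let $\Theta$ be uniform
on the unit sphere of $\R^n$. The Blaschke--Santal\'o inequality in $H$
and polar coordinates give
$$
\int\frac{d\nu(H)}{|P_HK|}\ge\int\frac{|A\cap H|}{\omega_k^2}\,d\nu(H)
=\frac{\E\|\Theta\|_A^{-k}}{\omega_k}
=\frac{\E\|G\|_A^{-k}}{\omega_k\,\E|G|^{-k}}
\ge\Big(\frac{c\sqrt{kn}}s\Big)^k .
$$
By H\"older's inequality,
$$
\Pk(K)\le|K|^{-1/n}\Big(\int\frac{d\nu(H)}{|P_HK|}\Big)^{-1/k}
\le C\sqrt{\frac nk\log\frac{en}k}.
$$
This and (\ref{eq:first}) prove the upper bound.
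\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:local}]
We use the lemma in Section~4 of \cite{KR}. It states that, for small
$\delta$, a body with $d_{BM}(K,\De)\le1+\delta$ has an affine image
that lies between $(1-C(n)\delta)\De$ and $\De$ and contains the
centroids of all facets of $\De$. (It rests on Klee's theorem \cite{Kl}
about circumscribed simplices of least volume.) So we may assume
(\ref{eq:normal}), with $\eps\le2C(n)\delta$. The definition of
$d_{BM}$ gives $\eps\ge\delta$, and the inequality follows from
Proposition~\ref{prop:local}.

To see that the exponent is optimal, let $x_0,\dots,x_n$ be barycentric
coordinates in $\De$, and put $K_t=\De\cap\{x_0\le1-t\}$ for small
$t>0$. The part removed is a translate of $t\De$. Hence
$|P_HK_t|\ge(1-t^k)|P_H\De|$ for every $H$, and
$$
\Pk(K_t)\ge(1-t^k)\,\Pk(\De).
$$
Let $z$ be the point with coordinates $(1-t,1,\dots,1)/(n+1-t)$.
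Checking the $n+2$ facet inequalities shows that
$z-K_t\subset(n-t)(K_t-z)$. If $d=d_{BM}(K_t,\De)$, it follows that a
translate of $(n-t)d\,\De$ contains $-\De$. This forces $(n-t)d\ge n$,
and so $d-1\ge t/n$. Since also $d\to1$ as $t\to0$, no exponent smaller
than $k$ is possible.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:asymp}]
By (\ref{eq:zj}), $Z^{1/(kn)}\sim\sqrt{2\pi e/n}$. Also
$(n!)^{1/n}\sim n/e$, while $(k!)^{1/n}$ and $\pi^{k/n}$ tend to $1$.
Thus (\ref{eq:K}) and (\ref{eq:makai}) give, uniformly in $K$,
$$
\Pk(K)\le(1+o(1))\sqrt{2\pi n/e}.
$$
In view of (\ref{eq:S}), the matching lower bound for $S$ will follow
once we show that $\limsup\,(\prod_jb_j)^{1/(kn)}\le1$.

Fix $0<\tau\le1$. By the first part of Proposition~\ref{prop:bj},
$b_j\le(C\sqrt k)^k$ for all $j>k$. Since $k=o(\log n)$, we have
$(\tau/6)^k=n^{-o(1)}$. So, for large $n$, the second part gives
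$b_j\le(1+\tau)^k+\tau\le(1+2\tau)^k$ for all $j\ge\sqrt n$. Therefore
$$
\Big(\prod_{j=k+1}^nb_j\Big)^{1/(kn)}
\le(C\sqrt k)^{1/\sqrt n}\,(1+2\tau).
$$
Let $n\to\infty$ and then $\tau\to0$.
\end{proof}

\begin{thebibliography}{BGVV}
\small

\bibitem[Bo]{Bo} S.~G. Bobkov, \emph{On Milman's ellipsoids and
$M$-position of convex bodies}, Contemp. Math. 545 (2011), 23--33.

\bibitem[BM]{BM} J. Bourgain and V.~D. Milman, \emph{New volume ratio
properties for convex symmetric bodies in $\R^n$}, Invent. Math. 88
(1987), 319--340.

\bibitem[BGVV]{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and
B.-H. Vritsiou, \emph{Geometry of Isotropic Convex Bodies}, Amer. Math.
Soc., 2014.

\bibitem[Bu]{Bu} A. Buchholz, \emph{Operator Khintchine inequality in
non-commutative probability}, Math. Ann. 319 (2001), 1--16.

\bibitem[Ca]{Ca} L.~A. Caffarelli, \emph{Monotonicity properties of
optimal transportation and the FKG and related inequalities}, Comm.
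Math. Phys. 214 (2000), 547--563.

\bibitem[CS]{CS} G. Chasapis and N. Skarmogiannis, \emph{Affine
quermassintegrals of random polytopes}, arXiv:1906.08015.

\bibitem[CoS]{CoS} M.~J. Colbrook and G. Stepaniants, \emph{An affine
reverse Faber--Krahn inequality via information decay},
arXiv:2611.02279.

\bibitem[DGT]{DGT} N. Dafnis, A. Giannopoulos and A. Tsolomitis,
\emph{Asymptotic shape of a random polytope in a convex body}, J.
Funct. Anal. 257 (2009), 2820--2839.

\bibitem[DP]{DP} N. Dafnis and G. Paouris, \emph{Estimates for the
affine and dual affine quermassintegrals of convex bodies}, Illinois J.
Math. 56 (2012), 1005--1021.

\bibitem[EL]{EL} R. Eldan and J. Lehec, \emph{Bounding the norm of a
log-concave vector via thin-shell estimates}, Lecture Notes in Math.
2116, Springer, 2014, 107--122.

\bibitem[GK]{GK} A. Giannopoulos and A. Koldobsky, \emph{Variants of
the Busemann--Petty problem and of the Shephard problem},
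arXiv:1601.02231.

\bibitem[Gr]{Gr} E.~L. Grinberg, \emph{Isoperimetric inequalities and
identities for $k$-dimensional cross-sections of convex bodies}, Math.
Ann. 291 (1991), 75--86.

\bibitem[KR]{KR} J. Kim and S. Reisner, \emph{Local minimality of the
volume-product at the simplex}, Mathematika 57 (2011), 121--134.

\bibitem[Kl]{Kl} V. Klee, \emph{Facet-centroids and volume
minimization}, Studia Sci. Math. Hungar. 21 (1986), 143--147.

\bibitem[LX]{LX} Y. Lian and F. Xue, \emph{A note on consequences of
Mahler's inequalities}, arXiv:2610.34396.

\bibitem[Lu1]{Lu1} E. Lutwak, \emph{A general isepiphanic inequality},
Proc. Amer. Math. Soc. 90 (1984), 415--421.

\bibitem[Lu2]{Lu2} E. Lutwak, \emph{Inequalities for Hadwiger's
harmonic quermassintegrals}, Math. Ann. 280 (1988), 165--175.

\bibitem[LYZ]{LYZ} E. Lutwak, D. Yang and G. Zhang, \emph{$L_p$ affine
isoperimetric inequalities}, J. Differential Geom. 56 (2000), 111--132.

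\bibitem[MY]{MY} E. Milman and A. Yehudayoff, \emph{Sharp isoperimetric
inequalities for affine quermassintegrals}, J. Amer. Math. Soc. 36
(2023), 1061--1101.

\bibitem[Mi]{Mi} V.~D. Milman, \emph{In\'egalit\'e de Brunn--Minkowski
inverse et applications \`a la th\'eorie locale des espaces norm\'es},
C. R. Acad. Sci. Paris S\'er. I 302 (1986), 25--28.

\bibitem[NPRZ]{NPRZ} F. Nazarov, F. Petrov, D. Ryabogin and A.
Zvavitch, \emph{A remark on the Mahler conjecture: local minimality of
the unit cube}, Duke Math. J. 154 (2010), 419--430.

\bibitem[OA]{OA} OpenAI, \emph{The symmetric Mahler conjecture and its
equality cases}, preprint, 2026, github.com/openai/math.

\bibitem[PPa]{PPa} G. Paouris and R. Pathak, \emph{Optimal mean width
and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem[PP]{PP} G. Paouris and P. Pivovarov, \emph{Small-ball
probabilities for the volume of random convex sets}, Discrete Comput.
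Geom. 49 (2013), 601--646.

\bibitem[Pi]{Pi} G. Pisier, \emph{Probabilistic methods in the geometry
of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986,
167--241.

\bibitem[Sc]{Sc} R. Schneider, \emph{Convex Bodies: The
Brunn--Minkowski Theory}, second edition, Cambridge Univ. Press, 2014.

\bibitem[Tz]{Tz} N. Tziotziou, \emph{Inequalities for sections and
projections of log-concave functions}, arXiv:2503.21494.

\bibitem[W]{W} E. Werner, \emph{Illumination bodies and affine surface
area}, Studia Math. 110 (1994), 257--269.

\bibitem[Zh]{Zh} G. Zhang, \emph{Restricted chord projection and affine
inequalities}, Geom. Dedicata 39 (1991), 213--222.

\end{thebibliography}

\end{document}
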